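\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ufv}{\mathsf{uf}}
\newcommand{\fv}{\mathsf{f}}
\newcommand{\cone}{M^{\circ}}
\newcommand{\yCone}{N_{\ufv}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\upClAlg}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
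\newcommand{\tB}{\widetilde{B}}
\newcommand{\frz}{\mathfrak{f}}
\newcommand{\supp}{\operatorname{\mathsf{supp}}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\Aut}{\operatorname{\mathsf{Aut}}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title{Theta bases are intrinsic to upper cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the theta basis of an upper cluster algebra depends only on the
underlying algebra: every isomorphism between such algebras sends theta
functions to scalar multiples of theta functions. More generally, theta bases
are compatible with localization at arbitrary elements. The results apply to
all injective-reachable seeds of full rank, and to their quantizations in the
skew-symmetric case. They follow from a characterization of theta bases by
valuations and a vanishing property of structure constants.
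\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fomin and Zelevinsky introduced cluster algebras \cite{FZ02} in order to
understand canonical bases and total positivity, and a quantization was given in
\cite{BZ05}. Following a conjecture of Fock and Goncharov \cite{FG09}, Gross,
Hacking, Keel and Kontsevich \cite{GHKK18} attached to a seed $t$ a family of
theta functions. For a large class of seeds, this family is a basis of the upper
cluster algebra $\upClAlg(t)$. Its quantum version was constructed in
\cite{DM21}.

The theta basis does not change when $t$ is mutated. But the algebra
$\upClAlg(t)$, typically the coordinate ring of a variety from Lie theory or
Teichm\"uller theory, has no preferred mutation class. Different constructions
can produce different cluster structures on one ring, which then have to be
compared, see for example \cite{Pre23}\cite{Wu26}. A variety can even carry
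cluster structures that are not related by mutations \cite{Zho20}. The mirror
symmetry conjectures of \cite{GHK15b} predict that the basis belongs to the
variety itself.

In this paper, we prove this prediction for theta bases of upper cluster
algebras.

\subsection*{Isomorphisms}

All our seeds have $B$-matrices of full rank, and the frozen variables are
inverted. We say that $t$ \emph{has a theta basis} if its theta functions
$\vartheta_m$, $m\in\Z^I$, are Laurent polynomials and form a basis of
$\upClAlg(t)$. Every injective-reachable seed, that is, every seed with a green
to red sequence, has a theta basis.

\begin{Thm}[Corollary \ref{cor:iso}]\label{thm:intro_iso}
Assume that the (quantum) seeds $t$ and $t'$ have theta bases. Then every
algebra isomorphism $\upClAlg(t')\simeq\upClAlg(t)$ sends each theta function to
a scalar multiple of a theta function.
\end{Thm}

The isomorphism is not assumed to respect clusters, positivity, a Poisson
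bracket or the bar involution.

\begin{Rem}
The closest result we know is due to Keel and Yu \cite{KY23}. They construct a
mirror algebra, together with a basis, from a smooth affine log Calabi--Yau
variety containing a torus, and they compare it with that of \cite{GHKK18} in
the skew-symmetric case. So their basis is unaffected by the choice of a cluster
structure on the \emph{dual} variety. Theorem \ref{thm:intro_iso} concerns the
variety on which the theta functions live. It allows singular varieties,
skew-symmetrizable matrices and quantum algebras.

For isomorphisms of combinatorial origin, such as quasi-isomorphisms
\cite{Fra16} and twist automorphisms \cite{KQW23}, invariance of the theta basis
comes from its invariance under mutations.
\end{Rem}

\subsection*{Localizations}

Let $\frz_Ft$ be the seed obtained by freezing a set $F$ of unfrozen vertices.
Then $\upClAlg(\frz_Ft)$ is the localization of $\upClAlg(t)$ at
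$\prod_{k\in F}x_k$. For injective-reachable $t$, Qin proved that the theta
basis of $\upClAlg(\frz_Ft)$ is obtained from that of $\upClAlg(t)$ by
localization \cite[Theorem 1.4, Section 6.4]{Qin24b}. Our main result extends
this to the localization at an arbitrary element, equipped with an arbitrary
cluster structure. Theorem \ref{thm:intro_iso} is the case $f=1$.

\begin{Thm}[Theorem \ref{thm:localization}]\label{thm:intro_loc}
Assume that the (quantum) seeds $t$ and $t'$ have theta bases, and that
$\upClAlg(t')\simeq\upClAlg(t)[f^{-1}]$ for some $f\in\upClAlg(t)$. Then $f$ is
a scalar multiple of a theta function $\vartheta_{m_0}$ of $t$. Up to scalars,
the theta functions of $t'$ are the elements $f^{-N}\vartheta_{m+Nm_0}$, where
$m\in\Z^I$ and $N$ is large enough.
\end{Thm}

\begin{Rem}
If a classical $\upClAlg(t)$ is factorial, every affine open subset of its
spectrum is principal. Then Theorem \ref{thm:intro_loc} applies to every open
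embedding between the two spectra. Examples are the splicing maps of
\cite{GKSS25}, which embed products of braid varieties into braid varieties.
These maps were conjectured there to be quasi-isomorphisms onto freezings. Their
compatibility with theta bases holds independently of that conjecture.
\end{Rem}

\subsection*{A characterization of theta bases}

The proof has two parts. First, we show that the monomial valuations of a seed
are determined by the algebra (Proposition \ref{prop:valuations}). Second, we
show that these valuations and the multiplication determine the theta basis.

\begin{Thm}[Theorem \ref{thm:characterization}]
Assume that $t$ has a theta basis. Up to scalars, it is the only basis of
$\upClAlg(t)$ that is valuatively independent, has piecewise linear valuations,
and is local.
\end{Thm}

Locality means that certain structure constants vanish (Definition
\ref{def:local}). Valuative independence of theta functions is a theorem of
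Cheung, Magee, Mandel and Muller \cite{CMMM25}, and it is an essential input.

We deduce the following consequences in Section \ref{subsec:applications}. The
automorphism group of $\upClAlg(t)$ is an extension of a countable group of
piecewise linear maps by the group of rescalings. The totally positive part is
determined by the algebra, up to a rescaling. When the cluster complex is dense,
the clusters themselves are determined by the algebra, up to units.

\begin{Rem}
We do not know whether the two cluster structures in Theorem
\ref{thm:intro_iso} must have the same clusters, up to units, when $t$ is
injective-reachable. This is a form of the reachability problem, which our proof
avoids and does not solve. We also do not prove the analog of Theorem
\ref{thm:intro_iso} for the common triangular bases or the generic bases.
\end{Rem}

\subsection*{Convention}

In the classical case, $\kk$ is a field of characteristic $0$ and $v=1$. In the
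quantum case, $\kk=\Q(v)$, and the principal parts of $B$-matrices are assumed
to be skew-symmetric. Algebras and their homomorphisms are over $\kk$. We write
$z\sim z'$ if $z\in\kk^{\times}z'$. A basis element \emph{occurs} in $z$, or is
a \emph{component} of $z$, if its coefficient in $z$ is nonzero.

\section{Preliminaries}

\subsection{Basics of cluster algebras}

We mostly use the notation of \cite{Qin24b}. A seed $t$ has a vertex set
$I=I_{\ufv}\sqcup I_{\fv}$, variables $x_i$, $i\in I$, and an integer matrix
$\tB=(b_{ik})_{i\in I,k\in I_{\ufv}}$ of full rank. There are positive integers
$d_k$ with $b_{jk}/d_j=-b_{kj}/d_k$ for $j,k\in I_{\ufv}$.

Let $\cone=\Z^I$ and $\yCone=\Z^{I_{\ufv}}$, with unit vectors $f_i$ and $e_k$,
and let $\yCone^{\geq0}=\N^{I_{\ufv}}$. The map $p^*:\yCone\to\cone$ given by
$p^*e_k=\sum_ib_{ik}f_i$ is injective. Put
$\langle m,n\rangle=\sum_km_kn_k/d_k$. For $n\neq0$, the hyperplane
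$n^{\perp}\subset\cone_{\R}$ contains $p^*n$.

In the quantum case, $t$ also carries a skew-symmetric form
$\lambda:\cone\times\cone\to\Z$ with $\lambda(f_i,p^*e_k)=\delta_{ik}\mathbf d$
for a positive integer $\mathbf d$. In the classical case we put $\lambda=0$.
The algebra $\LP(t)=\oplus_{m\in\cone}\kk x^m$ has the product
\[
x^m*x^{m'}=v^{\lambda(m,m')}x^{m+m'}.
\]
We call the nonzero scalar multiples of the $x^m$ the \emph{$t$-monomials}.
They are the units of $\LP(t)$, and every divisor of a unit is a unit. Those
$x^m$ with $m_k\geq0$ for all $k\in I_{\ufv}$ are the localized cluster
monomials of $t$. In the quantum case, the bar involution is the
anti-automorphism that fixes each $x^m$ and sends $v$ to $v^{-1}$.

Let $\Delta_t^+$ be the set of seeds obtained from $t$ by mutations. The upper
cluster algebra is $\upClAlg(t)=\bigcap_{s\in\Delta_t^+}\LP(s)$. It contains
all localized cluster monomials. The exchange relation has the form
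$x_k*x_k'\sim x^a+v^jx^{a+p^*e_k}$, where $x^a$ and $x^{a+p^*e_k}$ are cluster
monomials. Since $\tB$ has full rank, we have \cite{BFZ05}
\begin{equation}\label{eq:starfish}
\upClAlg(t)=\LP(t)\cap\bigcap_{k\in I_{\ufv}}\LP(\mu_kt).
\end{equation}

\subsection{Monomial valuations}

For $z=\sum c_mx^m\in\LP(t)$, let $\supp z=\{m\mid c_m\neq0\}$. Each
$\nu\in\Hom(\cone,\Z)$ defines a valuation
\[
\nu(z)=\min\{\nu(m)\mid m\in\supp z\},
\]
which extends to the (skew-)field of fractions of $\LP(t)$. We call these the
\emph{monomial valuations} of $t$ and denote their set by $\cV(t)$. Define
\[
D(t)=\{\nu\in\cV(t)\mid\nu(p^*e_k)>0,\ \forall k\in I_{\ufv}\},\qquad
P(t)=\cone\cap p^*(\Q_{\geq0}^{I_{\ufv}}).
\]
Since $p^*$ is injective, $D(t)$ is the set of lattice points of a nonempty open
cone. Its elements are strictly positive on $P(t)\setminus\{0\}$. The next
lemma follows from the duality of cones.

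\begin{Lem}\label{lem:support}
Let $z\in\LP(t)$ be nonzero and $m\in\cone$.

(1) If $\nu(z)\geq\nu(m)$ for all $\nu\in\cV(t)$, then $z\sim x^m$.

(2) If $\nu(z)\geq\nu(m)$ for all $\nu\in D(t)$, then $\supp z\subset m+P(t)$.
\end{Lem}

\begin{Def}
A family $\{B_a\}$ of nonzero elements of $\LP(t)$ is \emph{valuatively
independent} if, for every $\nu\in\cV(t)$ and every finite linear combination,
\[
\nu\Big(\sum c_aB_a\Big)=\min\{\nu(B_a)\mid c_a\neq0\}.
\]
\end{Def}

\section{A review of theta functions}

\subsection{Broken lines}

We recall what we need from \cite{GHKK18} and \cite{DM21}. The scattering
diagram of $t$ is a collection of walls in $\cone_{\R}$. Each wall lies in
$n_0^{\perp}$ for a primitive $n_0\in\yCone^{\geq0}$, and it carries a power
series in $x^{p^*n_0}$.

A broken line is a piecewise linear path $(-\infty,0]\to\cone_{\R}$ that ends at
a generic point. Each linear piece carries a monomial $cx^m$ and has velocity
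$-m$. We call $m$ the \emph{exponent} of the piece. The path bends only on
walls. A bend on a wall in $n_0^{\perp}$ adds a positive multiple of $p^*n_0$ to
the exponent. In the classical case, the new monomial is a term of $cx^m$ times
a power of the wall function, and this power is a positive multiple of
$|\langle m,n_0\rangle|$ depending only on $n_0$. These wall functions have
nonnegative coefficients.

The theta function $\vartheta_m$ is the sum of the final monomials of the broken
lines with initial monomial $x^m$ that end at a fixed generic point of the
positive chamber. We put $\vartheta_0=1$.

\begin{Thm}[{\cite{GHKK18}\cite{DM21}}]\label{thm:theta_facts}
(1) We have $\vartheta_m=x^m+\sum_{0\neq n\in\yCone^{\geq0}}c_nx^{m+p^*n}$ with
$c_n\in\N[v^{\pm}]$. Quantum theta functions are bar-invariant, and they
specialize to the classical ones at $v=1$.

(2) The localized cluster monomials of all seeds in $\Delta_t^+$ are theta
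functions.

(3) We have
\[
\vartheta_{m_1}*\vartheta_{m_2}=v^{\lambda(m_1,m_2)}
\sum_{e\in p^*\yCone^{\geq0}}\alpha(m_1,m_2;e)\,\vartheta_{m_1+m_2+e},
\]
with $\alpha(m_1,m_2;e)\in\N[v^{\pm}]$ and $\alpha(m_1,m_2;0)=1$. For nonzero
$m_1,m_2$, the coefficient $\alpha(m_1,m_2;e)$ is a sum over pairs of broken
lines with initial exponents $m_1,m_2$ whose final exponents add up to
$m_1+m_2+e$. Their common endpoint is any generic point close enough to
$m_1+m_2+e$.

(4) If $t$ is injective-reachable, then it has a theta basis.
\end{Thm}

For (4), see also \cite[Theorem 4.3.1]{Qin24a} and \cite[Section 6.4]{Qin24b}.
We put $\alpha(m_1,m_2;e)=0$ for $e\notin p^*\yCone^{\geq0}$. By (1), a quantum
theta function has the same support as its classical specialization.

\subsection{Valuations of theta functions}

In the rest of this section, we assume that $t$ has a theta basis. We use the
following theorem only for Laurent polynomials and finite sums.

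\begin{Thm}[{\cite{CMMM25}}]\label{thm:CMMM}
The classical theta functions of $t$ are valuatively independent over $\Q$.
\end{Thm}

\begin{Lem}\label{lem:independence}
The (quantum) theta functions are valuatively independent over $\kk$.
\end{Lem}

\begin{proof}
Take $\nu\in\cV(t)$ and a finite sum $\sum c_m\vartheta_m$ with nonzero
coefficients. Let $S$ be the union of the supports of these $\vartheta_m$.
Choose $\tilde\nu\in\cV(t)$ that is injective on $S$ and preserves the strict
inequalities between the values of $\nu$ on $S$. The exponents at which
$\tilde\nu$ is minimal on the sets $\supp\vartheta_m$ are pairwise distinct.
Otherwise a rational combination of two classical theta functions would
contradict Theorem \ref{thm:CMMM}. Hence the $\tilde\nu$-minimal element of $S$
lies in the support of the sum. It is also $\nu$-minimal in $S$.
\end{proof}

The next lemma can also be derived from the theta reciprocity of \cite{CMMM25}.
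We give a direct proof, in which broken lines are rescaled as in \cite{CMN22}.

\begin{Lem}\label{lem:PL}
For each $\nu\in\cV(t)$, the function $g(m)=\nu(\vartheta_m)$ is the minimum of
finitely many linear forms $\cone\to\Z$.
\end{Lem}

\begin{proof}
We may work in the classical case. Since $\vartheta_{m_1+m_2}$ occurs in
$\vartheta_{m_1}\vartheta_{m_2}$, Lemma \ref{lem:independence} shows that $g$ is
superadditive. Take a broken line with initial exponent $m$ and multiply all its
exponents by $N\geq1$. After reparametrization, we obtain a broken line with
initial exponent $Nm$, because wall functions have nonnegative coefficients. So
$N\cdot\supp\vartheta_m\subset\supp\vartheta_{Nm}$. It follows that
$g(Nm)=Ng(m)$.

Let $h:\cone\to\Z$ be any superadditive and homogeneous function, and let
$u\in\cone$. The integers $h(w+Nu)-Nh(u)$ are nondecreasing in $N$ and at most
$-h(-w)$. Let $h_u(w)$ be their limit. Then $h_u\geq h$, and $h_u$ is again
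superadditive and homogeneous. It satisfies $h_u(w+u)=h_u(w)+h(u)$ for all $w$.
Moreover, if $h(w+u')=h(w)+h(u')$ for all $w$, then $h_u(w+u')=h_u(w)+h(u')$ for
all $w$.

Starting from $g$, apply this operation for $u=m$, and then for each $u=f_i$. We
obtain a linear form $\ell\geq g$ with $\ell(m)=g(m)$. There are only finitely
many integral linear forms $\ell\geq g$, since
$g(f_i)\leq\ell(f_i)\leq-g(-f_i)$.
\end{proof}

\subsection{Locality}

Let $L$ be a lattice, and fix a Euclidean norm on $L_{\R}$. A point is
\emph{$R$-deep} in an open convex cone $\sigma\subset L_{\R}$ if the closed ball
of radius $R$ around it lies in $\sigma$. We allow $\sigma=L_{\R}$. Adding an
element of the closure $\overline\sigma$ to an $R$-deep point gives an $R$-deep
point.

\begin{Def}\label{def:local}
A basis $\{B_a\}_{a\in L}$ of an algebra is \emph{local} if, for each nonzero
$c\in L$, there are a finite set $\cH_c$ of rational hyperplanes in $L_{\R}$ and
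a number $R_c>\|c\|$ with the following property. The element $B_{a_1+a_2+c}$
does not occur in $B_{a_1}*B_{a_2}$ whenever there is an open convex cone
$\sigma$ satisfying one of these conditions.
\begin{itemize}
\item[(L1)] $\sigma$ meets no member of $\cH_c$, the point $a_2$ is $R_c$-deep
in $\sigma$, and $a_1+c\in\overline\sigma$.
\item[(L2)] $\sigma$ meets at most one member of $\cH_c$, this member does not
contain $c$, and both $a_1$ and $a_2$ are $R_c$-deep in $\sigma$.
\end{itemize}
\end{Def}

\begin{Prop}\label{prop:theta_local}
The theta basis $\{\vartheta_m\}_{m\in\cone}$ is local.
\end{Prop}

\begin{proof}
We may assume that $c=p^*n$ with $0\neq n\in\yCone^{\geq0}$, and that $a_1$ and
$a_2$ are nonzero. Put
\[
\cH_c=\{n_1^{\perp}\mid0\neq n_1\in\yCone^{\geq0},\ n_1\leq n\},\qquad
R_c=1+\max_{0\leq n_1\leq n}\|p^*n_1\|.
\]
Suppose that broken lines $\gamma_1,\gamma_2$ contribute to $\alpha(a_1,a_2;c)$.
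In both cases $a_1+a_2+c\in\sigma$, so we may take their endpoint in $\sigma$.
They bend only on members of $\cH_c$. All exponents of $\gamma_i$ have the form
$a_i+p^*n_1$ with $0\leq n_1\leq n$.

Traced backward from its endpoint, a broken line moves in the direction of its
current exponent. Hence $\gamma_i$ lies in $\sigma$ if $a_i$ is $R_c$-deep in
$\sigma$.

In case (L1), $\gamma_2$ therefore does not bend. So the final exponent of
$\gamma_1$ is $a_1+c\in\overline\sigma$. Its last piece, traced backward, stays
in $\sigma$ and meets no member of $\cH_c$. Thus $\gamma_1$ does not bend
either, which contradicts $c\neq0$.

In case (L2), all bends take place on a single hyperplane $H$ with $c\notin H$.
Each of them changes an exponent by a vector of $H$. These changes add up to
$c$, a contradiction.
\end{proof}

\section{Monomial valuations under localization}\label{sec:valuations}

Let $t$ and $t'$ be seeds, either both classical or both quantum. We write
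$\upClAlg(t')=\upClAlg(t)[f^{-1}]$ if $\upClAlg(t)$ is identified with a
subalgebra of $\upClAlg(t')$, the element $f\in\upClAlg(t)$ is invertible in
$\upClAlg(t')$, and every element of $\upClAlg(t')$ has the form $f^{-N}*z$ with
$z\in\upClAlg(t)$. We assume this throughout the section. Then $\LP(t)$ and
$\LP(t')$ have the same (skew-)field of fractions.

Being a unit of $\LP(t')$, the element $f$ is a $t'$-monomial. Choose $N$ such
that $Y=f^N*\prod_kx_k(t')$ lies in $\upClAlg(t)$, where $k$ runs over the
unfrozen vertices of $t'$. Put $X=f*Y$. Then $X\in\upClAlg(t)$ is a
$t'$-monomial, and
\begin{equation}\label{eq:X}
X^A*z\in\upClAlg(t)\quad\text{for every $t'$-monomial $z$ and all large $A$.}
\end{equation}

In the classical case, the proof below uses the description of toric valuations
by the poles of a volume form, as in \cite{GHK15a}. In the quantum case, it uses
a familiar separation of eigenvectors in a quantum torus.

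\begin{Prop}\label{prop:valuations}
We have $\cV(t')\subset\cV(t)$.
\end{Prop}

\begin{proof}
\emph{Classical case.} Let $r=|I|$, which is the transcendence degree of the
field of fractions. For a seed $s$, let $\omega_s=\bigwedge_i\dlog x_i(s)$. An
exchange relation expresses $x_kx_k'$ in terms of the other variables, so
$\omega_{\mu_kt}=\pm\omega_t$.

We first show that $\omega_t\sim\omega_{t'}$. By \eqref{eq:X}, we have
$\LP(t')=\upClAlg(t)[X^{-1}]$. So the local ring $\mathcal O$ of $\LP(t')$ at a
height one prime is also the local ring of $\upClAlg(t)$ at a height one prime.
By \eqref{eq:starfish}, $\upClAlg(t)$ is a finite intersection of Krull domains
with a common field of fractions. Hence $\mathcal O$ is the local ring, at a
height one prime, of $\LP(t)$ or of some $\LP(\mu_kt)$, see
\cite[Theorem 12.3]{Mat86}. Thus both $\omega_t$ and $\omega_{t'}$ generate
$\bigwedge^r\Omega^1_{\mathcal O/\kk}$. Since this holds for every $\mathcal O$,
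the ratio $u=\omega_t/\omega_{t'}$ is a $t'$-monomial.

Let $\nu\in\cV(t')$ be primitive. A wedge product of $r$ logarithmic
differentials has at most a simple pole along $\nu$, and $\omega_{t'}$ has
exactly a simple pole. Therefore $\nu(u)\geq0$. As $\nu$ is arbitrary, $u$ is
constant.

So $\omega_t$ has a pole along each primitive $\nu\in\cV(t')$. Choose a basis
$z_1,\ldots,z_r$ of the group $\{x^m\mid m\in\cone\}$ of Laurent monomials of
$t$ such that $\nu(z_i)=0$ for $i\geq2$. The residue of $\omega_t$ along $\nu$
is
\[
\pm\nu(z_1)\,\dlog\overline z_2\wedge\cdots\wedge\dlog\overline z_r,
\]
where the bars denote classes in the residue field. It is nonzero. Hence
$\nu(z_1)\neq0$, and $\overline z_2,\ldots,\overline z_r$ are algebraically
independent over $\kk$. So every nonzero Laurent polynomial in $z_2,\ldots,z_r$
has value $0$, and $\nu\in\cV(t)$. The same follows for the nonnegative
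multiples of $\nu$.

\emph{Quantum case.} Let $\nu\in\cV(t')$, and let $K\subset\cone$ be the kernel
of the form $\lambda$ of $t$. If $a\in K$, then
$\mathbf d\,a_k=\lambda(a,p^*e_k)=0$ for all $k\in I_{\ufv}$. So $x^a$ is a unit
of $\upClAlg(t)$, and hence a $t'$-monomial. Distinct $a\in K$ give
non-proportional $t'$-monomials. Therefore
$\nu(\sum_{a\in K}c_ax^a)=\min_{c_a\neq0}\nu(x^a)$.

Write any $z\in\LP(t)$ as $\sum_jz_j$, where the $z_j$ are supported on distinct
cosets of $K$. Choose $b\in\cone$ such that $\lambda(b,\ )$ takes distinct
values on these cosets. Then the $z_j$ are eigenvectors of conjugation by $x^b$,
with distinct eigenvalues. So each $z_j$ is a $\kk$-linear combination of the
elements $x^{ib}*z*x^{-ib}$, all of which have value $\nu(z)$. Consequently
$\nu(z)=\min_j\nu(z_j)=\min_{m\in\supp z}\nu(x^m)$.
\end{proof}

\begin{Cor}\label{cor:monomials}
Assume that $t$ has a theta basis. Then every $t'$-monomial that lies in
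$\upClAlg(t)$ is a scalar multiple of a theta function of $t$.
\end{Cor}

\begin{proof}
Let $z$ be such a $t'$-monomial, and let $\vartheta_m$ occur in $z$. By
Proposition \ref{prop:valuations} and Lemma \ref{lem:independence}, we have
$\nu(\vartheta_m)\geq\nu(z)$ for all $\nu\in\cV(t')$. Since
$\vartheta_m\in\LP(t')$, Lemma \ref{lem:support}(1) gives $\vartheta_m\sim z$.
\end{proof}

\section{A characterization of theta bases}

\begin{Thm}\label{thm:characterization}
Assume that $t$ has a theta basis. Let $L$ be a lattice, and let
$\cB=\{B_a\}_{a\in L}$ be a basis of $\upClAlg(t)$ with the following
properties.
\begin{enumerate}
\item $\cB$ is valuatively independent.
\item For each $\nu\in\cV(t)$, the function $a\mapsto\nu(B_a)$ is the minimum of
finitely many linear forms $L\to\Z$.
\item $\cB$ is local.
\end{enumerate}
Then there is a piecewise linear bijection $\phi:\cone\to L$ such that
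$B_{\phi(m)}\sim\vartheta_m$ for all $m\in\cone$.
\end{Thm}

The proof occupies this section. We first match the labels of the two bases, and
then compare the bases order by order. The second part is modeled on the fact
that a scattering diagram is determined by its incoming walls
\cite[Section 1]{GHKK18}. We write $D=D(t)$ and $P=P(t)$.

\subsection{Matching the labels}

We say that $z\in\LP(t)$ has \emph{degree} $m$ if
$m\in\supp z\subset m+P$.

\begin{Lem}\label{lem:labels}
For each $m\in\cone$, there is a unique $\phi(m)\in L$ such that $B_{\phi(m)}$
has degree $m$. The map $\phi$ is bijective.
\end{Lem}

\begin{proof}
If $B_a$ occurs in $\vartheta_m$, then $\nu(B_a)\geq\nu(\vartheta_m)=\nu(m)$ for
all $\nu\in D$. So $\supp B_a\subset m+P$ by Lemma \ref{lem:support}(2). At
least one of these $B_a$ contains $x^m$. Choose one and denote its label by
$\phi(m)$. The map $\phi$ is injective.

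Take any $a\in L$. Choose $\nu\in D$ that is injective on $\supp B_a$, and let
$m$ be the point of $\supp B_a$ at which it is minimal. If $a\neq\phi(m)$, a
nontrivial combination of $B_a$ and $B_{\phi(m)}$ would have value greater than
$\nu(m)$, contrary to (1). This proves surjectivity and uniqueness.
\end{proof}

Let $b_m$ be the scalar multiple of $B_{\phi(m)}$ in which $x^m$ has coefficient
$1$. Suppose that $z\in\upClAlg(t)$ satisfies $\supp z\subset m+P$. By valuative
independence and Lemma \ref{lem:support}(2), all components of $z$, in either
basis, have degrees in $m+P$. Hence the coefficients of $b_m$ and of
$\vartheta_m$ in $z$ both equal that of $x^m$. In particular, we have finite
sums
\begin{align}
b_m&=\vartheta_m+\sum_{0\neq e\in P}\delta_e(m)\,\vartheta_{m+e},
\label{eq:delta}\\
b_{m_1}*b_{m_2}&=v^{\lambda(m_1,m_2)}\sum_{e\in P}\beta(m_1,m_2;e)\,
b_{m_1+m_2+e},\qquad\beta(m_1,m_2;0)=1.\label{eq:beta}
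\end{align}
Moreover, each of $b_m$ and $\vartheta_m$ occurs in the other. So
\begin{equation}\label{eq:same_values}
\nu(b_m)=\nu(\vartheta_m)\qquad\text{for all }\nu\in\cV(t).
\end{equation}

By a \emph{region} of a finite set of hyperplanes, we mean a connected component
of the complement of their union. Regions are open convex cones.

\begin{Lem}\label{lem:shear}
(1) The map $\phi$ extends to a homeomorphism $\cone_{\R}\to L_{\R}$ with the
following property. There is a finite set of rational hyperplanes such that, on
each of its regions $\sigma$, the map $\phi$ agrees with a lattice isomorphism
$\phi_\sigma:\cone\to L$.

(2) For any such set of hyperplanes, let two regions $\sigma,\tau$ share a facet
that spans a hyperplane $H$. Put $H'=\phi_\sigma(H)=\phi_\tau(H)$. Then
$\phi_\sigma(w)-\phi_\tau(w)\in H'$ for all $w\in\cone$.
\end{Lem}

\begin{proof}
(1) Let $\psi=\phi^{-1}$. We have $\nu(\psi(a))=\nu(B_a)$ for $\nu\in D$, and
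$D$ contains a basis of $\Hom(\cone,\Q)$. By assumption (2) of the theorem,
$\psi$ extends to a continuous map $L_{\R}\to\cone_{\R}$ that is linear and
rational on the cones of a finite rational fan.

By homogeneity, $\psi$ is bijective on rational points. Its image is closed, so
it is surjective. The set $\{(a,a')\mid\psi(a)=\psi(a')\}$ is a finite union of
rational polyhedral cones whose rational points lie on the diagonal. So $\psi$
is injective. Therefore the linear pieces of $\psi$ on the maximal cones are
invertible, and $\phi$ is continuous and piecewise linear too.

The lattice points of a nonempty open cone generate the lattice. Hence the
linear pieces of both $\psi$ and $\phi$ are integral, and they are lattice
isomorphisms.

(2) The maps $\phi_\sigma$ and $\phi_\tau$ agree on $H$. They induce
isomorphisms $\cone/(\cone\cap H)\to L/(L\cap H')$ of infinite cyclic groups. If
these differed by a sign, then $\phi(\sigma)$ and $\phi(\tau)$ would meet. So
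they are equal.
\end{proof}

\subsection{The first discrepancy}

It remains to show that all $\delta_e$ in \eqref{eq:delta} vanish. Fix
$\nu_0\in D$. We argue by induction on the positive integer $\nu_0(e)$. So fix
$0\neq e\in P$, and assume that $\delta_{e_1}=0$ whenever
$\nu_0(e_1)<\nu_0(e)$. Write $\delta=\delta_e$.

Substitute \eqref{eq:delta} into both sides of \eqref{eq:beta}, and compare the
coefficients of $\vartheta_{m_1+m_2+e}$. By the induction hypothesis, we obtain
\begin{equation}\label{eq:cocycle}
\alpha(m_1,m_2;e)+v^{\lambda(e,m_2)}\delta(m_1)+v^{\lambda(m_1,e)}\delta(m_2)
=\beta(m_1,m_2;e)+\delta(m_1+m_2).
\end{equation}
Call a pair $(m_1,m_2)$ \emph{free} if
$\alpha(m_1,m_2;e)=\beta(m_1,m_2;e)=0$. By \eqref{eq:cocycle}, if $\delta$
vanishes at two of the points $m_1,m_2,m_1+m_2$ for a free pair, then it
vanishes at the third.

The coefficient $\beta(m_1,m_2;e)$ is nonzero exactly when
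$B_{\phi(m_1)+\phi(m_2)+c}$ occurs in $B_{\phi(m_1)}*B_{\phi(m_2)}$, where
\begin{equation}\label{eq:c}
c=\phi(m_1+m_2+e)-\phi(m_1)-\phi(m_2).
\end{equation}
We write $\cH_e,R_e$ for the data of Definition \ref{def:local} for the theta
basis, and $\cH_c',R_c'$ for those of $\cB$.

\begin{Lem}\label{lem:incoming}
For each $w\in\cone$, we have $\delta(w+Ne)=0$ for all large $N$.
\end{Lem}

\begin{proof}
Choose $\nu\in\cV(t)$ with $\nu(e)<0$, and put $g(m)=\nu(\vartheta_m)$. Then
$g(e)\leq\nu(e)<0$. By Lemma \ref{lem:PL}, for large $N$ we have
\[
g(w+(N+1)e)=g(w+Ne)+g(e)<g(w+Ne).
\]
By \eqref{eq:same_values}, the last term equals $\nu(b_{w+Ne})$. So Lemma
\ref{lem:independence} shows that $\vartheta_{w+(N+1)e}$ does not occur in
$b_{w+Ne}$.
\end{proof}

\subsection{Propagation across hyperplanes}

Start with a set of hyperplanes as in Lemma \ref{lem:shear}(1). Add the members
of $\cH_e$. For each of the finitely many linear pieces $\phi_\sigma$, add also
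the hyperplanes $\phi_\sigma^{-1}(H')$, $H'\in\cH'_{\phi_\sigma(e)}$. Denote the
resulting finite set by $\cH$. From now on, regions are those of $\cH$. A region
$\sigma$ meets no member of $\cH_e$, and $\phi(\sigma)$ meets no member of
$\cH'_{\phi_\sigma(e)}$.

Choose $R\geq R_e$ so large that, for every region $\sigma$, the map
$\phi_\sigma$ sends $R$-deep points of $\sigma$ to $R'_{\phi_\sigma(e)}$-deep
points of $\phi(\sigma)$. We call the $R$-deep lattice points of a region simply
\emph{deep}.

If $m_1$ and $m_2$ are deep in the same region $\sigma$, then $m_1+e\in\sigma$,
and \eqref{eq:c} gives $c=\phi_\sigma(e)$. Condition (L1) holds for both bases.
Thus:
\begin{equation}\label{eq:deep_free}
\text{any two deep points of the same region form a free pair.}
\end{equation}

\begin{Lem}\label{lem:deep}
We have $\delta(m)=0$ for every deep point $m$ of every region $\sigma$.
\end{Lem}

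\begin{proof}
It is enough to find $u\in\overline\sigma\cap\cone$ such that
\begin{equation}\label{eq:goal}
\delta(w+Nu)=0\qquad\text{for }w\in\{m,2m\}\text{ and all large }N.
\end{equation}
Indeed, the pair $(m,m+Nu)$ is free by \eqref{eq:deep_free}, so
\eqref{eq:goal} implies $\delta(m)=0$.

We use induction on the number of hyperplanes of $\cH$ that strictly separate
$\sigma$ from $e$. If there are none, then $e\in\overline\sigma$. By Lemma
\ref{lem:incoming}, we can take $u=e$.

Otherwise, $\sigma$ has a facet whose hyperplane $H$ strictly separates $\sigma$
from $e$. In particular, $e\notin H$. Let $\tau$ be the region on the other side
of this facet. By induction, $\delta$ vanishes on the deep points of $\tau$. Put
$H'=\phi_\tau(H)$ and
\[
c_w=\phi_\tau(w+e)-\phi_\sigma(w),\qquad w\in\{m,2m\}.
\]
By Lemma \ref{lem:shear}(2), we have $c_w-\phi_\tau(e)\in H'$. Hence
$c_w\notin H'$, and in particular $c_w\neq0$.

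Since $P\neq\{0\}$ and $\tB$ has full rank, we have $|I|\geq2$. So we can choose
a nonzero lattice point $u$ in the relative interior of the facet, such that
$\phi(u)$ lies on no member of $\cH'_{c_m}\cup\cH'_{c_{2m}}$ other than $H'$.
The point $u$ lies on no member of $\cH$ other than $H$.

Fix $w\in\{m,2m\}$. Choose $w_1$ such that both $w_1$ and $w_1+w$ are deep in
$\tau$, and put
\[
m_1=w_1+Nu,\qquad m_2=w+Nu.
\]
Then $m_1$ and $m_1+m_2$ are deep in $\tau$, while $m_2$ is deep in $\sigma$. So
$\delta(m_1)=\delta(m_1+m_2)=0$. We claim that $(m_1,m_2)$ is free for large
$N$, which gives \eqref{eq:goal}.

Take an open convex cone containing $u$ that meets no member of $\cH_e$ other
than $H$. For large $N$, both $m_1$ and $m_2$ are $R_e$-deep in it. As
$e\notin H$, condition (L2) gives $\alpha(m_1,m_2;e)=0$.

Next, we have $m_1+m_2+e\in\tau$ and $\phi_\sigma(u)=\phi_\tau(u)=\phi(u)$.
Therefore
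\[
\phi(m_1)=\phi_\tau(w_1)+N\phi(u),\qquad\phi(m_2)=\phi_\sigma(w)+N\phi(u),
\]
and the vector \eqref{eq:c} equals $c_w$ for every $N$. Take an open convex cone
containing $\phi(u)$ that meets no member of $\cH'_{c_w}$ other than $H'$. For
large $N$, both $\phi(m_1)$ and $\phi(m_2)$ are $R'_{c_w}$-deep in it. As
$c_w\notin H'$, condition (L2) gives $\beta(m_1,m_2;e)=0$. This proves the
claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:characterization}]
Take any $m\in\cone$, and put $c=\phi(m+e)-\phi(m)\neq0$. Choose a region
$\sigma$ with $m+e\in\overline\sigma$. Cut $\sigma$ by the hyperplanes
$\phi_\sigma^{-1}(H')$, $H'\in\cH_c'$, and let $\sigma_0$ be one of the
resulting open cones with $m+e\in\overline{\sigma_0}$.

Let $m_2=Nu$, where $u\in\sigma_0\cap\cone$ and $N$ is large. Then $m_2$ and
$m+m_2$ are deep in $\sigma$. By Lemma \ref{lem:deep}, $\delta$ vanishes at both
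points.

Condition (L1) for $\sigma$ gives $\alpha(m,m_2;e)=0$. Since $\phi$ is linear on
$\overline\sigma$, we have $\phi(m+m_2+e)=\phi(m+e)+\phi(m_2)$. So the vector
\eqref{eq:c} for the pair $(m,m_2)$ is $c$. The cone $\phi(\sigma_0)$ meets no
member of $\cH_c'$, its closure contains $\phi(m)+c$, and $\phi(m_2)$ is
$R_c'$-deep in it. Thus (L1) also gives $\beta(m,m_2;e)=0$.

The pair $(m,m_2)$ is free, and hence $\delta(m)=0$. This completes the
induction on $\nu_0(e)$. We conclude that $b_m=\vartheta_m$ for all $m$.
\end{proof}

\begin{Eg}
Locality cannot be dropped. Take the Kronecker quiver with principal
coefficients, and put $y_k=x^{p^*e_k}$. It has theta functions
\[
\vartheta_g=x^g(1+y_1+y_1y_2),\qquad
\vartheta_{2g}=\vartheta_g^2-2x^{2g}y_1y_2,
\]
where $x^{2g}y_1y_2$ is a monomial in the frozen variables, and hence a theta
function. Its exponent is the midpoint of two points of $\supp\vartheta_{2g}$.
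Replacing $\vartheta_{2g}$ by $\vartheta_{2g}+x^{2g}y_1y_2$, we obtain another
valuatively independent basis with the same valuations.
\end{Eg}

\section{Theta bases under localization}

\subsection{The main theorem}

In this subsection, $\vartheta_m$ always denotes a theta function of $t$, and
$\cone$ is the lattice of $t$.

\begin{Thm}\label{thm:localization}
Assume that $t$ and $t'$ have theta bases and that
$\upClAlg(t')=\upClAlg(t)[f^{-1}]$. Then $f\sim\vartheta_{m_0}$ for some
$m_0\in\cone$. For each $m\in\cone$, the line spanned by
$f^{-N}*\vartheta_{m+Nm_0}$ is independent of $N$ when $N$ is large. These lines
are exactly the lines spanned by the theta functions of $t'$, and the resulting
bijection between the labels is piecewise linear.
\end{Thm}

Let $X$ be as in \eqref{eq:X}. By Corollary \ref{cor:monomials}, we may rescale
$f$ and $X$ so that both are theta functions of $t$. Write $f=\vartheta_{m_0}$.
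We call $\vartheta_m$ \emph{stable} if $f^j*\vartheta_m\sim\vartheta_{m+jm_0}$
for all $j\geq0$.

\begin{Lem}\label{lem:stable}
For each $m$ and all large $N$, every component of $f^N*\vartheta_m$ is stable.
In particular, $\vartheta_{m+Nm_0}$ is stable.
\end{Lem}

\begin{proof}
For $z=\sum c_{m'}\vartheta_{m'}$ with $c_{m'}\in\N[v^{\pm}]$, define its length
$\ell(z)=\sum c_{m'}|_{v=1}$. By Theorem \ref{thm:theta_facts}(3),
multiplication by a theta function does not decrease the length. By Corollary
\ref{cor:monomials}, multiplication by $f$ preserves the length if all
components of $z$ are $t'$-monomials.

For large $A$, \eqref{eq:X} shows that $X^A*\vartheta_m$ is a sum of
$t'$-monomials lying in $\upClAlg(t)$. So its components are $t'$-monomials, by
Corollary \ref{cor:monomials} again. Since $X$ and $f$ commute up to a power of
$v$, we obtain
\[
\ell(f^N*\vartheta_m)\leq\ell(X^A*f^N*\vartheta_m)
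=\ell(f^N*X^A*\vartheta_m)=\ell(X^A*\vartheta_m).
\]
Thus the nondecreasing sequence $\ell(f^N*\vartheta_m)$ is eventually constant.
From then on, every component $\vartheta_{m'}$ of $f^N*\vartheta_m$ satisfies
$\ell(f^j*\vartheta_{m'})=1$ for all $j$. Since $\vartheta_{m'+jm_0}$ occurs in
$f^j*\vartheta_{m'}$, this component is stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:localization}]
For each $m\in\cone$, choose $N$ such that $\vartheta_{m+Nm_0}$ is stable, and
put $B_m=f^{-N}*\vartheta_{m+Nm_0}$. Then
\begin{equation}\label{eq:B}
f^N*B_m\sim\vartheta_{m+Nm_0}\qquad\text{for all large }N.
\end{equation}
So the $B_m$ are linearly independent. By Lemma \ref{lem:stable}, they span
$\upClAlg(t)[f^{-1}]=\upClAlg(t')$. We verify the assumptions of Theorem
\ref{thm:characterization} for the seed $t'$ and the basis
$\{B_m\}_{m\in\cone}$.

(1) By Proposition \ref{prop:valuations}, each $\nu\in\cV(t')$ belongs to
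$\cV(t)$. So valuative independence follows from \eqref{eq:B} and Lemma
\ref{lem:independence}.

(2) By Lemma \ref{lem:PL}, the function $g(m)=\nu(\vartheta_m)$ is the minimum
of finitely many linear forms. For large $N$, we have
$\nu(B_m)=g(m+Nm_0)-Ng(m_0)$. This is the minimum at $m$ of those forms that
take the value $g(m_0)$ at $m_0$.

(3) If $\vartheta_m$ is stable, then $\vartheta_m*f\sim f*\vartheta_m$, as we
see by applying the bar involution in the quantum case. So $f$ commutes with
each $B_m$ up to a scalar. By \eqref{eq:B}, for large $N$ the element
$B_{m_1+m_2+c}$ occurs in $B_{m_1}*B_{m_2}$ if and only if
\[
\alpha(m_1+Nm_0,m_2+Nm_0;c)\neq0.
\]
We use the data $\cH_c,R_c$ of the theta basis of $t$, given by Proposition
\ref{prop:theta_local}. Choose an open convex cone $\sigma_0\ni m_0$ that meets
only those members of $\cH_c$ that contain $m_0$. If $m_0=0$, we take
$\sigma_0=\cone_{\R}$. Given an open convex cone $\sigma$, put
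\[
\widetilde\sigma=\sigma_0\cap(\sigma+\R m_0).
\]
A member of $\cH_c$ that meets $\widetilde\sigma$ contains $m_0$, and so it
meets $\sigma$. If $m$ is $R_c$-deep in $\sigma$, then $m+Nm_0$ is $R_c$-deep in
$\widetilde\sigma$ for large $N$. If $m\in\overline\sigma$, then $m+Nm_0$ lies
in the closure of $\widetilde\sigma$ for large $N$. Hence (L1) or (L2) for
$(m_1,m_2,\sigma)$ implies the same condition for
$(m_1+Nm_0,m_2+Nm_0,\widetilde\sigma)$. So $\{B_m\}$ is local.

Theorem \ref{thm:characterization} now shows that the $B_m$ are the theta
functions of $t'$, up to scalars and a piecewise linear change of labels.
\end{proof}

Taking $f=1$, we obtain Theorem \ref{thm:intro_iso}.

\begin{Cor}\label{cor:iso}
Assume that $t$ and $t'$ have theta bases. For every isomorphism
$\Phi:\upClAlg(t')\to\upClAlg(t)$, there is a piecewise linear bijection
$\phi:\cone(t)\to\cone(t')$ such that
$\Phi(\vartheta^{t'}_{\phi(m)})\sim\vartheta^t_m$ for all $m$.
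\end{Cor}

\begin{Eg}
The frozen variables must be inverted. For the exchange relation
$x_1x_1'=1+x_2$ with $x_2$ frozen and not inverted, the algebra is the
polynomial ring $\kk[x_1,x_1']$. Its automorphism $x_1\mapsto x_1+x_1'$,
$x_1'\mapsto x_1'$ does not preserve the theta basis.
\end{Eg}

\subsection{Applications}\label{subsec:applications}

Assume that $t$ has a theta basis. The group of \emph{rescalings}
\[
G(t)=\Hom(\cone/p^*\yCone,\kk^{\times})
\]
acts on $\LP(t)$ by $x^m\mapsto\chi(m)x^m$. An element $\chi$ multiplies
$\vartheta_m$ by $\chi(m)$, so $G(t)$ acts on $\upClAlg(t)$.

\begin{Cor}\label{cor:aut}
The group $\Aut\upClAlg(t)$ acts on the labels $\cone$ of the theta basis by
piecewise linear bijections, with kernel $G(t)$. In particular,
$\Aut\upClAlg(t)/G(t)$ is countable.
\end{Cor}

\begin{proof}
The action is given by Corollary \ref{cor:iso}. An element of its kernel
rescales each $x_i$, so it acts on $\LP(t)$ through a character $\chi$ of
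$\cone$. It also rescales the cluster variable $x_k'$, which has the form
$x^m+x^{m+p^*e_k}$. Hence $\chi(p^*e_k)=1$.
\end{proof}

For comparison, automorphism groups of rank $2$ cluster algebras were computed
in \cite{BD15}. Rigidity of quantum tori was used in \cite{Yak14} to determine
the automorphisms of the positive parts of quantum groups.

For $\kk=\C$, the totally positive part of $\operatorname{Spec}\upClAlg(t)$ is
the set of points at which all $x_i$ are real and positive. Equivalently, all
theta functions are positive there. Let $\upClAlg_{\Z}(t)$ denote the upper
cluster algebra over $\Z$.

\begin{Cor}
Let $t$ and $t'$ be classical seeds with theta bases over $\kk=\C$.

(1) Every isomorphism $\upClAlg(t')\to\upClAlg(t)$, after composition with a
suitable rescaling, sends theta functions to positive real multiples of theta
functions. It then identifies the totally positive parts.

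(2) Every ring isomorphism $\upClAlg_{\Z}(t')\to\upClAlg_{\Z}(t)$, after
composition with a suitable rescaling by signs, sends the theta basis exactly
onto the theta basis.
\end{Cor}

\begin{proof}
(1) Write $\Phi(\vartheta^{t'}_{\phi(m)})=c(m)\vartheta_m$. Both bases have
nonnegative structure constants. So $c(m_1)c(m_2)/c(m)$ is a positive real
number whenever $\vartheta_m$ occurs in $\vartheta_{m_1}\vartheta_{m_2}$. Taking
$m=m_1+m_2$, we see that $\chi=c/|c|$ is a character of $\cone$. The two terms
of the $k$-th exchange relation give $\chi(p^*e_k)=1$. Now compose $\Phi$ with
$\chi^{-1}\in G(t)$.

(2) By Theorem \ref{thm:theta_facts}(1), the theta functions are unitriangular
over $\Z$ with respect to Laurent monomials. So they form $\Z$-bases of the two
rings. Hence $c(m)=\pm1$, and $c=\chi$.
\end{proof}

The degrees of the localized cluster monomials of a seed $s\in\Delta_t^+$ are
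the lattice points of a cone $\mathfrak C^s\subset\cone_{\R}$. We say that the
cluster complex is \emph{dense} if the union of these cones is dense. This holds
in finite type, and for all marked surfaces except the closed ones with one
puncture \cite{Yur20}. In the next statement, $t'$ is not assumed to have a
theta basis.

\begin{Cor}
Assume that the cluster complex of $t$ is dense, and that
$\upClAlg(t')=\upClAlg(t)[f^{-1}]$. Then $\LP(t')=\LP(s)$ for some
$s\in\Delta_t^+$, and $f$ is a scalar multiple of a localized cluster monomial
of $s$. In particular, any two cluster structures on $\upClAlg(t)$ have the same
clusters up to units.
\end{Cor}

\begin{proof}
Let $S$ be the set of those $m\in\cone$ for which $\vartheta_m$ is a
$t'$-monomial. By Corollary \ref{cor:monomials}, it is a monoid, and
$X\sim\vartheta_a$ for some $a\in S$. For any $m$ and large $A$, all components
of $X^A*\vartheta_m$ are $t'$-monomials. So $Aa+m\in S$, and $S$ generates the
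group $\cone$.

By density, $S$ contains a point in the interior of some $\mathfrak C^s$. The
corresponding theta function is a unit of $\LP(t')$, and it is divisible by
every unfrozen variable of $s$. Hence all variables of $s$ are $t'$-monomials,
and $\LP(s)\subset\LP(t')$. The larger algebra is free over the smaller one,
with a basis of $t'$-monomials. Since they have the same (skew-)field of
fractions, they are equal.

The $s$-monomials that lie in $\upClAlg(t)$ are the scalar multiples of the
localized cluster monomials of $s$. This gives the claim about $f$. When $f=1$,
the same description holds for $t'$. So the unfrozen variables of $s$ and of
$t'$ both represent the free generators of this monoid modulo its units.
\end{proof}

\end{document}
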